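\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\h}{\mathsf h}
\newcommand{\HH}{\mathcal H}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\title[The six-vertex model above the KPZ crossover]{Convergence of the stochastic six-vertex model to the Airy process at all scales above the KPZ crossover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stochastic six-vertex model in a quadrant with step initial data, asymmetry parameter $t$, and arbitrary row and column parameters. All of these may vary with the size of the system. Let $\sigma$ be the natural scale of the height fluctuations. We prove that the rescaled height function converges to the Airy process, uniformly on compact sets, under the single hypothesis $(1-t)\sigma\to\infty$. The hypothesis is sharp in the sense that the KPZ equation appears when $(1-t)\sigma$ is of order one. The proof is a Lindeberg replacement, based on the commutation of lines and one exponential moment identity. It uses no Fredholm determinant or line ensemble for the six-vertex model.
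\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Preface}
Kardar, Parisi and Zhang \cite{KPZ} predicted that a one-dimensional growing interface at time $T$ fluctuates on the scale $T^{1/3}$ and decorrelates on the scale $T^{2/3}$. For growth from a corner, the limit should be the Airy process of \cite{PS} minus a parabola. For the classical determinantal models this is known along every sequence of parameters for which the fluctuation scale diverges \cite{DNV}.

The stochastic six-vertex model has an asymmetry parameter $t\in[0,1)$, and the determinantal methods apply directly only at $t=0$. Its one-point Tracy--Widom limit was proved in \cite{BCG}. Dimitrov \cite{Dim} proved two-point convergence to the Airy process for the homogeneous model, near the diagonal, when $t$ and the spectral parameter are small. He proposed removing these restrictions, and pointed to the limit $t\to1$ as a reason for doing so. Aggarwal, Corwin and Hegde \cite{ACH1,ACH2} then proved convergence to the Airy sheet, the directed landscape and the KPZ fixed point for all \emph{fixed homogeneous} parameters. At the other extreme, when $1-t$ is of the order of the inverse fluctuation scale, the limit is the KPZ equation \cite{BO,CGST}. We know of no multi-point theorem that covers the range between these two regimes, or general inhomogeneous parameters.

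\textbf{We show that the Airy process is the limit in the whole range above the KPZ equation scaling, in every direction of the rarefaction fan, and for arbitrary inhomogeneous parameters.}

\subsection{Main result}
Fix $t\in[0,1)$ and positive numbers $x_1,\dots,x_N$ and $y_1,y_2,\dots$ with $x_iy_j<1$. One up-right path enters each row of $\{1,\dots,N\}\times\mathbb Z_{\ge1}$ from the left, and none enters from below. If a single path reaches the vertex $(i,j)$, it goes straight with probability
\[
b_2=\frac{1-x_iy_j}{1-tx_iy_j}\quad\text{if it is horizontal},\qquad b_1=tb_2\quad\text{if it is vertical},
\]
and turns otherwise. If two paths reach the vertex, they use both outgoing edges. Let $H(i,j)$ be the number of paths leaving $[1,i]\times[1,j]$ through its top side.

Put $q_i=x_i/(1+x_i)$ and $p_j=y_j/(1+y_j)$, so that $p_j+q_i<1$. We call $q_i(1-q_i)$ and $p_j(1-p_j)$ the \emph{sizes} of column $i$ and row $j$, and assume that the rows have infinite total size. Let $W$ be the total size of the columns. Let $m(s)$ be the largest $m$ such that the first $m$ rows have total size at most $s$. Define
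\begin{gather*}
\sigma^3=\frac12\sum_{i\le N}q_i(1-q_i)(1-2q_i)+\frac12\sum_{j\le m(W)}p_j(1-p_j)(1-2p_j),\qquad \kappa=\sum_{i\ge1}\frac{t^i}{1-t^i},\\
M_\tau=m(W+2\tau\sigma^2),\qquad
\mathfrak h(\tau)=\sigma^{-1}\Big(H(N,M_\tau)+\kappa-\sum_{i\le N}q_i-\sum_{j\le M_\tau}p_j\Big).
\end{gather*}
We write $\mathcal A$ for the stationary Airy process.

\begin{theorem}\label{main}
Along any sequence of such models with $(1-t)\sigma\to\infty$, the process $\mathfrak h(\tau)$ converges in distribution to $\mathcal A(\tau)-\tau^2$, uniformly on compact subsets of $\R$.
\end{theorem}

The law of $H$ is symmetric under exchanging rows and columns. Taking $x_i=y_j=a$ therefore gives the following statement in the notation of \cite{Dim}, where $h(n+1,M)=M-H(n,M)$.

\begin{corollary}
Fix $a\in(0,1)$ and let $t=t_M\in[0,1)$ satisfy $(1-t_M)M^{1/3}\to\infty$. Put $n=\lfloor M+sM^{2/3}\rfloor$, $\sigma_a=\frac{a^{1/3}(1-a)^{1/3}}{1+a}$ and $\tau=\frac{sa^{1/3}}{2(1-a)^{2/3}}$. Then, as a process in $s$,
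\[
\frac{M-h(n+1,M)+\kappa-\frac a{1+a}(M+n)}{\sigma_aM^{1/3}}\ \Longrightarrow\ \mathcal A(\tau)-\tau^2 .
\]
\end{corollary}

\begin{remark}
Replacing $(x_i,y_j)$ by $(x_i/u,uy_j)$ leaves the model unchanged but moves $M_0$. In the homogeneous case $M_0/N$ sweeps out the whole rarefaction fan $(a^2,a^{-2})$ as $u$ varies. Theorem \ref{main} assumes no uniformity, so the direction may approach the edge of the fan, and $a$ may tend to $0$ or to $1$.
\end{remark}

\begin{remark}
The hypothesis cannot be weakened to $\sigma\to\infty$ and $\liminf(1-t)\sigma>0$. In the scalings of \cite{BO,CGST} the product $(1-t)\sigma$ is of order one, and the limit is the narrow wedge solution of the KPZ equation, whose one-point law is not Tracy--Widom. Also, $\kappa\sim(1-t)^{-1}\log\frac1{1-t}$ as $t\to1$. This shift is invisible for fixed $t$, but near the threshold it is much larger than $\sigma$.
\end{remark}

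\subsection{Outline}
We enlarge the model by lines of a second kind, called \emph{spikes}. These behave like queues, and in the limit a column spike becomes one line of Brownian last passage percolation. All lines commute in law.

We cut the model into $K^3$ pieces and replace them one at a time by a single spike. By commutation, each piece may be moved to the corner before it is replaced, and it then changes the heights by roughly $\sigma/K$. A fixed block of auxiliary spikes next to the corner makes the rest of the system depend smoothly on this change. The Taylor expansion to third order involves only quantities that are computed by one exponential moment identity, and these agree for the piece and its replacement. Each step thus costs about $K^{-4}$, and the total cost tends to zero. The final model is Brownian last passage percolation with $K^3$ lines.

Section \ref{S2} defines the enlarged model, and Section \ref{S3} derives the moment identity. Section \ref{S4} reduces Theorem \ref{main} to three propositions, which are proved in Sections \ref{S5} and \ref{S6}. Section \ref{S7} proves the smoothing lemma, and Section \ref{S8} discusses related methods.

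\section{The vertex model with spikes}\label{S2}
This section introduces spikes and collects the properties that we use. Throughout, $\epsilon=1-t$, $0^0=1$ and $(a;t)_k=\prod_{i=0}^{k-1}(1-at^i)$.

\subsection{Definitions and notation}
Each row or column is either \emph{ordinary} or a \emph{spike}, and has a positive parameter. The parameters of two crossing lines of the same kind have product less than one. For a line $\rho$ and $u>0$, put $\Pi(u;\rho)=1+uy$ if $\rho$ is ordinary with parameter $y$. Put $\Pi(u;\rho)=1/(u\beta;t)_\infty$ if $\rho$ is a spike with parameter $\beta<1/u$. Let $\nu(u;\rho)$ be the law on $\mathbb Z_{\ge0}$ with generating function $\Pi(su;\rho)/\Pi(u;\rho)$. It is Bernoulli in the first case, and has weights proportional to $(u\beta)^k/(t;t)_k$ in the second. We extend $\Pi$ multiplicatively to lists of lines.

Edges carry labels in $\mathbb Z_{\ge0}$, which lie in $\{0,1\}$ on ordinary lines. A vertex with input $g$ from below and $g'$ from the left sends $g+c$ up and $g'+c$ to the right. The random integer $c$ is chosen as follows.
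\begin{enumerate}
\item[(V1)] If both lines are ordinary, then $c=1$ with probability $1-b_2$ when $(g,g')=(0,0)$, and $c=-1$ with probability $1-b_1$ when $(g,g')=(1,1)$. Otherwise $c=0$.
\item[(V2)] If the column is a spike with parameter $\beta$ and the row is $\rho$, draw a \emph{creation variable} $V\sim\nu(\beta;\rho)$. If $\rho$ is ordinary and $V=1$, then $c=1-g'$. Otherwise, test the $g'$ incoming units one at a time. If $\bar g$ vertical units remain, the tested unit passes through with probability $t^{\bar g}$, which we call a \emph{push}. If it does not pass, it is annihilated together with one vertical unit. With $J$ the number of annihilations, $c=V-J$.
\item[(V3)] If the row is a spike, use the mirror image of (V2).
\end{enumerate}
Under (V2), the output to the right is always $V$ plus the number of pushes. For two spikes, (V2) and (V3) agree, because
\begin{equation}\label{J}
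\PP(J=j)=\frac{t^{(g-j)(g'-j)}(t;t)_g(t;t)_{g'}}{(t;t)_j(t;t)_{g-j}(t;t)_{g'-j}}
\end{equation}
is symmetric in $g$ and $g'$.

The height function vanishes at the origin, and its increments are the labels. Boundary inputs are zero unless stated otherwise. If all lines are ordinary, vertical labels count paths and horizontal labels count their absence, so we recover $H$. We write $H(X,Y)$ for the top right height of the rectangle with columns $X$ and rows $Y$.

\subsection{Basic properties}
The following commutation property is known.

\begin{proposition}\label{perm}
Let $i_1\le\dots\le i_d$ and $j_1\ge\dots\ge j_d$. The joint law of the heights $H(i_l,j_l)$ is unchanged by any reordering of the lines that preserves, for each $l$, the set of the first $i_l$ columns and the set of the first $j_l$ rows.
\end{proposition}

Indeed, assign to each ordinary line the one-variable specialization of Hall--Littlewood functions, and to each spike the dual specialization. The heights along a down-right path are then distributed as the lengths of the partitions in the corresponding Hall--Littlewood process, and the proposition follows from the branching rule.

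This matching is built one vertex at a time, so the kinds of lines may be mixed freely. At each vertex one uses a random local move on partitions that realizes the skew Cauchy identity and updates lengths by the rule of that vertex. For (V1), see \cite{BBW,BM}. For (V2) and (V3), after transposing partitions, the move is the $q$-randomized row insertion of \cite{MP} with $q=t$. Its first rows evolve as the Bernoulli $q$-PushTASEP when one line is a spike, and as the geometric $q$-PushTASEP when both are. These are the rules above. See also \cite{BMP} for a unified treatment.

\begin{lemma}\label{attr}
Consider one rectangle with two sets of boundary inputs.
\begin{enumerate}
\item[(i)] If only the left inputs are increased, there is a coupling in which all horizontal labels weakly increase and all vertical labels weakly decrease. The mirror statement also holds.
\item[(ii)] If the inputs differ by $D$ in $\ell^1$, there is a coupling in which each label and each height differs by at most $D$.
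\end{enumerate}
\end{lemma}
\begin{proof}
In each rule, adding one unit to an input can be coupled so that $c$ changes by $0$ or $-1$. For two spikes, check this for $g'$ and use the symmetry of \eqref{J}. An extra unit on the left therefore travels along a single up-right path. It appears as an extra unit on horizontal edges and as a missing unit on vertical edges, and it raises by one the heights on one side of this path. Now change the inputs one unit at a time.
\end{proof}

\begin{lemma}\label{burke}
Suppose that the boundary inputs are independent, with law $\nu(1/u;\rho)$ on each column $\rho$ and $\nu(u;\rho)$ on each row $\rho$. Then the outputs of the rectangle are independent and have the same laws.
\end{lemma}
\begin{proof}
It suffices to treat one vertex. If at least one line is ordinary, detailed balance holds between $(g,0)$ and $(g+1,1)$, or the mirror pair. The ratio of the two transition probabilities and the ratio of the two weights both equal $xy$ under (V1), and both equal $\beta y/(1-t^{g+1})$ under (V2). For two spikes, \eqref{J} shows that $J$ is independent of $(g-J,g'-J)$ and has the law of $V$. Replacing $J$ by $V$ preserves the joint law.
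\end{proof}

\begin{lemma}\label{two}
Run two copies of a column spike with the same horizontal inputs and creation variables, using one uniform variable for each test. Suppose that their vertical labels initially differ by $d\ge0$. Then $d$ is nonincreasing and stays nonnegative, and it drops by one exactly when only the lower copy pushes. The expected number of pushes that the upper copy makes while $d>1/\epsilon$ is at most $1/\epsilon$.
\end{lemma}
\begin{proof}
Every push of the upper copy is a push of the lower one. A push of the lower copy is shared with probability $t^d$, and otherwise it lowers $d$. So the expectation is at most $\sum_{d>1/\epsilon}t^d/(1-t^d)\le1/\epsilon$.
\end{proof}

Finally, the heights around a crossing of two spikes satisfy
\begin{equation}\label{maxplus}
H_{NE}=\max(H_{NW},H_{SE})+V+U,\qquad U=\min(g,g')-J\ge0 .
\end{equation}
Given the inputs, $U$ is independent of $V$ and is dominated by a sum of independent Bernoulli$(t^i)$ variables, $i\ge1$. To see this, assume $g'\le g$ and note that the $i$-th last unit to be tested meets at least $i$ vertical units. In particular, $\E s^U\le e^{(s-1)/\epsilon}$ for $s\ge1$.

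\section{Prelimit formula}\label{S3}
We now derive the exact formula on which the proof rests, together with its asymptotic consequences.

\subsection{An exponential moment}
For columns $X$ and rows $Y$, put $\Phi(u)=\log\Pi(u;Y)-\log\Pi(1/u;X)$.

\begin{proposition}\label{ejs}
Let $0<u<u'$ and $s=u'/u$. Suppose that the spikes in $X$ have parameters less than $u$, and those in $Y$ have parameters less than $1/u'$. Add a column spike $u$ on the right and a row spike $1/u'$ on top. Let $\Lambda$ be the top right height minus the creation variable of the top right vertex. Then $\E s^\Lambda=e^{\Phi(u')-\Phi(u)}$.
\end{proposition}
\begin{proof}
Move the two new spikes to the left and bottom by Proposition \ref{perm}. There they make no pushes, so the height is $V+\Lambda'$. Here $V$ is the creation variable where they cross, and $\Lambda'$ is the height of $(X,Y)$ with independent left inputs $\nu(u;\cdot)$ and bottom inputs $\nu(1/u';\cdot)$. The variable $V$ is independent of $\Lambda'$, and it plays the same role for $\Lambda$. Cancelling its generating function shows that $\Lambda$ and $\Lambda'$ have the same law.

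Write $\Lambda'$ as the sum of the bottom inputs and the right outputs. Tilting by $s$ to the power of the first sum turns the bottom laws into $\nu(1/u;\cdot)$ and produces the factor $\Pi(1/u;X)/\Pi(1/u';X)$. By Lemma \ref{burke}, the right outputs then contribute $\Pi(u';Y)/\Pi(u;Y)$.
\end{proof}

\subsection{Scaling regime}
From now on we work along a sequence with $\epsilon\sigma\to\infty$. Limits and $o(1)$ terms refer to this sequence, with all other parameters fixed. \emph{All bounds on probabilities and expectations are understood up to an additive $o(1)$.}

A spike of \emph{rate} $\alpha\in\R$ has parameter $e^{-\alpha/\sigma}$. We write $X+\alpha$ and $Y+\gamma$ for lists with one more spike appended. If $(X,Y)$ contains $k$ spikes, put
\[
\h(X,Y)=\sigma^{-1}\Big(H(X,Y)-\sum q_i-\sum p_j-(k-1)\kappa\Big),
\]
where the sums run over its ordinary lines. Its \emph{profile}, defined up to an additive constant, is
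\[
\Psi(z)=\Psi^\circ(z)+\sum_{\text{column spikes}}\log(z+\alpha)-\sum_{\text{row spikes}}\log(\gamma-z),
\]
where $\alpha$ and $\gamma$ are the rates, and
\[
\Psi^\circ(z)=\lim\Big[\sum_j\Big(\log(1-p_j+p_je^{z/\sigma})-\frac{p_jz}\sigma\Big)-\sum_i\Big(\log(1-q_i+q_ie^{-z/\sigma})+\frac{q_iz}\sigma\Big)\Big].
\]
This limit will exist in every case we consider. Subtracting a constant $c$ from all scaled heights corresponds to subtracting $cz$ from $\Psi$. Transposing the model replaces $\Psi(z)$ by $-\Psi(-z)$. A real interval is \emph{free} for $(X,Y)$ if all its points satisfy $-\alpha<z<\gamma$ for all of these rates.

Since $i\epsilon t^{(i-1)/2}\le1-t^i\le i\epsilon$, we have $t^\kappa\le\epsilon$ and $\sum_{i\ge1}t^i/(1-t^i)^2\le2\epsilon^{-2}$. Hence, uniformly for bounded real $c$,
\begin{equation}\label{kappa}
\sum_{i\ge1}\frac{t^ie^{-c/\sigma}}{1-t^ie^{-c/\sigma}}=\kappa+O(\sigma^{-1}\epsilon^{-2})=\kappa+o(\sigma).
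\end{equation}
So, on a compact free interval and up to an additive constant,
\[
\Phi(e^{z/\sigma})=\Psi(z)+\frac z\sigma\Big(\sum q_i+\sum p_j+k\kappa\Big)+o(1).
\]

Where spikes of rates $\alpha$ and $\gamma$ cross, $V$ is a sum of independent geometric variables with parameters $t^ie^{-(\alpha+\gamma)/\sigma}$, $i\ge0$. The first has the law of $\lfloor\sigma\Exp(\alpha+\gamma)\rfloor$, where $\Exp(c)$ is exponential with rate $c$. The others are controlled by \eqref{kappa}. Thus \eqref{maxplus} becomes
\begin{equation}\label{lpp}
\h_{NE}=\max(\h_{NW},\h_{SE})+\Exp(\alpha+\gamma)+E .
\end{equation}
Here $|E|\le E'$, where $E'$ is independent of the inputs and of the exponential variable, and $\E e^{\theta E'}\to1$ for every $\theta$. Proposition \ref{ejs} and \eqref{maxplus} now give the following.

\begin{corollary}\label{mgf}
If $-\alpha<\gamma$ and $[-\alpha,\gamma]$ is free for $(X,Y)$, then
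\[
\E\exp\big((\alpha+\gamma)\max\{\h(X+\alpha,Y),\h(X,Y+\gamma)\}\big)\to e^{\Psi(\gamma)-\Psi(-\alpha)}.
\]
\end{corollary}

The next lemma says that a spike whose height is large stops feeling its input.

\begin{lemma}\label{catch}
Let $\theta>0$, and let $[-\alpha-\theta,-\alpha]$ be free for $(X,Y)$. Continue $X+\alpha$ through any finite list $Y^+$ of further rows, whose spikes have rates greater than $-\alpha$. Let $P$ be the number of pushes of the column $\alpha$ in $Y^+$. Then for all $y\in\R$ and $\eta>0$,
\[
\PP(P>\eta\sigma)\le\PP\big(\h(X+\alpha,Y)<y\big)+e^{\Psi(-\alpha)-\Psi(-\alpha-\theta)-\theta y}.
\]
\end{lemma}
\begin{proof}
Put $u=e^{-(\alpha+\theta)/\sigma}$, $u'=e^{-\alpha/\sigma}$ and $s=u'/u$. Consider an auxiliary column with the same horizontal inputs. It has parameter $u$ in $Y$ and parameter $u'$ in $Y^+$, where we couple it to the true column as in Lemma \ref{two}. Let $\tilde H$ be its final height, and let $B$ be the sum of the creation variables in $Y^+$.

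Write $\E_u$ for the expectation when the parameter is $u$ throughout. Changing it to $u'$ in $Y^+$ is a tilt by $s^B$. Since $\tilde H\le\Lambda$, Proposition \ref{ejs} for the rows $Y\cup Y^+$ gives
\[
\E s^{\tilde H-B}=\E_us^{\tilde H}\cdot\frac{\Pi(u;Y^+)}{\Pi(u';Y^+)}\le e^{\Phi(u')-\Phi(u)},
\]
with $\Phi$ computed for $(X,Y)$.

Now $\tilde H-B$ is the auxiliary height after $Y$ plus the number of auxiliary pushes in $Y^+$. So on the event $\tilde H-B\le H(X+\alpha,Y)-\eta'\sigma$, the difference $d$ in Lemma \ref{two} stays above $\eta'\sigma>1/\epsilon$. Then $P\le\eta\sigma$, except with probability $1/(\eta\epsilon\sigma)$. Apply Markov's inequality to $s^{\tilde H-B}$ and let $\eta'\to0$.
\end{proof}

\begin{lemma}\label{super}
Let $b\in\R$, $w>0$ and $L\ge10$, and let $[b-L/w,b+L/w]$ be free for $(X,Y)$. Suppose that $\psi(\theta)=\Psi(b+\theta/w)-\Psi(b)-\theta\Psi'(b)/w$ is analytic and satisfies $|\psi(\theta)-\theta^2|\le|\theta|^2/2$ for complex $|\theta|\le L$. For $0\le r\le1$, put
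\[
\xi=\frac{\h(X+\alpha,Y)-\Psi'(b)}w,\qquad \xi_r=\frac{\h(X,Y+\gamma)-\Psi'(b)}w,\qquad\text{where }\alpha=-b,\ \gamma=b+\frac rw .
\]
Then for each integer $A\ge1$, with $C_A$ depending only on $A$:
\begin{enumerate}
\item[(i)] $\E e^{\theta\xi_r}\le e^{-\theta L/4}$ for $0<\theta\le L$;
\item[(ii)] $\PP(|\xi|>\sqrt L)\le C_AL^{-A}$;
\item[(iii)] $\PP(P>\eta\sigma)\le C_AL^{-A}$ for every $\eta>0$, with $P$ as in Lemma \ref{catch}.
\end{enumerate}
\end{lemma}
\begin{proof}
Corollary \ref{mgf} on $[b-L/w,b+r/w]$ gives $\E e^{(L+r)\xi_r}\le e^{3/2-L^2/2}$, and Jensen's inequality gives (i).

The same corollary on $[b,b+\theta/w]$, combined with (i), gives $|\E e^{\theta\xi}-e^{\psi(\theta)}|\le e^{-\theta L/4}$ for $0<\theta\le1$. We may assume $L\ge4A^2$. Up to an error $C_Ae^{-\sqrt L/4}$, the moment $\E(1-e^{\xi/\sqrt L})^{2A}$ is then a finite difference of $e^\psi$ of order $2A$ with step $L^{-1/2}$. By Cauchy's estimates it is at most $C_AL^{-A}$, which proves (ii).

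For (iii), apply Lemma \ref{catch} with $\theta=L/w$ and $y=\Psi'(b)-w\sqrt L$. The exponent there is at most $L^{3/2}-L^2/2$.
\end{proof}

\begin{remark}\label{cubic}
Suppose that $|\Psi''(z)-2z|\le C$ on the disc $|z-b|\le b/2$, whose real diameter is free, and that $b$ is large in terms of $C$. Then Lemma \ref{super} applies with $w=\sqrt b$ and $L=b^{3/2}/2$.
\end{remark}

\section{Multi-point convergence}\label{S4}
Here we set up the interpolation, state three propositions about it, and deduce Theorem \ref{main}.

\subsection{The interpolation}
Lay the columns side by side on $[0,W]$, each occupying an interval whose length is its size. Let $q(s)$ be the resulting step function, and define $p(s)$ from the rows in the same way. We say that a line lies in an interval if its right endpoint does. Then
\[
\sigma^3=\int_0^W(1-p-q)\,ds+O(1),
\]
and the integrand lies in $(0,1)$.

Let $I\subset[0,W]$ and $I'$ be intervals with $|I\triangle I'|=O(\sigma^2)$. Suppose that $\sigma^{-2}(|I'|-|I|)\to c$ and $\sigma^{-3}\int_I(1-p-q)\to\delta$. Then the columns in $I$ and the rows in $I'$ have profile
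\begin{equation}\label{prof}
\Psi^\circ(z)=\delta z^3/3+cz^2/2 .
\end{equation}
To see this, put $\phi(p,\zeta)=e^\zeta/(1-p+pe^\zeta)^2$. The expression defining $\Psi^\circ$ vanishes to second order at $0$, and its second derivative is
\[
\sigma^{-2}\Big(\int_{I'}\phi(p,z/\sigma)\,ds-\int_I\phi(1-q,z/\sigma)\,ds+O(1)\Big).
\]
Uniformly in $p$ and $q$, we have $\phi=1+O(\zeta)$ and $\phi(p,\zeta)-\phi(1-q,\zeta)=(1-p-q)(2\zeta+O(\zeta^2))$. This gives \eqref{prof}.

Fix $\tau_1<\dots<\tau_d$ and a bounded Lipschitz function $F$ on $\R^d$. Let $R$ be a large integer, and put $K=R^{21}$. Choose $0=w_0<\dots<w_{K^3}=W$ so that $\int(1-p-q)$ is the same over each interval $(w_{k-1},w_k]$. These intervals have length $\gg\sigma^2$. Put $w_k'=w_k-k\sigma^2/K^2$. The $k$-th \emph{piece} consists of the columns $X_k$ in $(w_{k-1},w_k]$ and the rows $Y_k$ in $(w'_{k-1},w'_k]$.

\emph{Model $k$} is obtained by deleting the first $k$ pieces and adding $k$ column spikes of rate $K$. Let $\mathbf h_k\in\R^d$ be the vector of its scaled heights to the right of all columns, at the original rows $M_{\tau_l}$, minus $k/K$. Thus $\mathbf h_0=(\mathfrak h(\tau_l))_l$. Model $K^3$ has only spikes as columns, and its rows up to $M_\tau$ have total size $(K+2\tau)\sigma^2+O(1)$.

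Let $n=70$. We use two lists of auxiliary spikes:
\begin{itemize}
\item $S$ consists of $n$ columns, with rates $(\alpha_1,\alpha_2,\alpha_3)=(3R^3,2R^3,R^3)$ and $\alpha_i=(n+1-i)R$ for $i\ge4$;
\item $S'$ consists of $n+10$ rows of rate $R^3$, followed by one row of rate $R$.
\end{itemize}
Define $\mathbf h_k^+$ like $\mathbf h_k$, but with $S$ added, and with $S'$ added below the row $M_{\tau_1}$.

For independent standard Brownian motions $B_i$, let $L_1=B_1$ and $L_i(x)=B_i(x)+\max_{0\le x'\le x}(L_{i-1}(x')-B_i(x'))$.

\begin{proposition}\label{P1}
For fixed $R$, we have $\mathbf h_{K^3}\Rightarrow\big(L_{K^3}(K+2\tau_l)-2K^2-2\tau_lK\big)_l$.
\end{proposition}

\begin{proposition}\label{P2}
For $k\in\{0,K^3\}$, we have $\lim_{R\to\infty}\limsup|\E F(\mathbf h^+_k)-\E F(\mathbf h_k)|=0$.
\end{proposition}

\begin{proposition}\label{P3}
There is $C$ such that, for all large $R$ and all $1\le k\le K^3$,
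\[
\limsup|\E F(\mathbf h^+_{k-1})-\E F(\mathbf h^+_k)|\le CR^{20}K^{-4}.
\]
\end{proposition}

\subsection{Proof of Theorem \ref{main}}\mbox{}

\step1 The process $L_k$ is distributed as the top particle of Dyson Brownian motion \cite{OY}. It is classical (see \cite{DOV}) that
\[
k^{1/6}\big(L_k(1+2\tau k^{-1/3})-2\sqrt k-2\tau k^{1/6}\big)\Rightarrow\mathcal A(\tau)-\tau^2\qquad\text{as }k\to\infty .
\]
By Brownian scaling, the limit in Proposition \ref{P1} tends to $(\mathcal A(\tau_l)-\tau_l^2)_l$ as $R\to\infty$. The errors in Proposition \ref{P3} add up to $CR^{20}/K=C/R$. Together with Proposition \ref{P2}, this proves convergence of finite-dimensional distributions.

\step2 We prove tightness on $[-T,T]$. Insert a column spike of rate $-b$ at the far left, with $b$ large. By Lemma \ref{attr}(i), the increments of $H(N,\cdot)$ can only increase. By Proposition \ref{perm}, the new increments have the same law as when the spike is placed last. In that position they are its creation variables plus its pushes.

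Apply Lemma \ref{super}(iii) to the rows up to $M_{-T}$, using \eqref{prof} and Remark \ref{cubic}. The later pushes number $o(\sigma)$, outside an event whose probability tends to $0$ as $b\to\infty$. Outside this event, and up to $o(1)$, the increments of $\mathfrak h$ are bounded above by those of a random walk that converges to a Brownian motion with drift.

Let $\omega$ be the oscillation of this walk on $[\tau',\tau'']$. Then $\mathfrak h(\tau'')-\omega-o(1)\le\mathfrak h\le\mathfrak h(\tau')+\omega+o(1)$ on that interval. Apply this on a fine mesh. Step 1 and the continuity of $\mathcal A$ then give tightness in the uniform norm. \qed

\section{Asymptotic analysis: Part I}\label{S5}
This section proves Propositions \ref{P1} and \ref{P2}. Both depend on the fact that the label of a spike quickly reaches the level $\kappa$.

\subsection{A preliminary result}

\begin{lemma}\label{relax}
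Fix $\alpha,b\in\R$ and $w>0$. Let a column spike of rate $\alpha$ cross ordinary rows of total size $(w+o(1))\sigma^2$, with independent inputs of law $\nu(e^{b/\sigma};\cdot)$ and any initial label. Then its final label $g$ satisfies $\PP(g<\kappa-\eta\sigma)\to0$ for every $\eta>0$.
\end{lemma}
\begin{proof}
By Lemma \ref{attr}(i), we may start from the label $0$ and take $b$ as large as we like. Compare with the stationary copy from Lemma \ref{burke}. At each time its label has the law of $\kappa+\sigma\Exp(\alpha+b)+o(\sigma)$.

The number of pushes of the stationary copy equals the total input, minus the total creation, plus the change in its label. After division by $\sigma$, the first difference converges to a Gaussian with mean $(\alpha+b)w$ and variance $2w$. So there are more than $\sigma$ pushes, with probability tending to $1$ as $b\to\infty$. By Lemma \ref{two}, in that case the two final labels differ by at most $1/\epsilon=o(\sigma)$, except with probability $1/(\epsilon\sigma)$.
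\end{proof}

\subsection{Proof of Proposition \ref{P1}}
Index the rows by $x$, their cumulative size divided by $\sigma^2$. Let $\h_i(x)$ be the scaled height after $i$ columns. Write $\h_i=\mathsf B_i+P_i$, where $\mathsf B_i$ is the scaled sum of the creation variables of column $i$, centered by $\sum p_j$. Then $P_1=0$, and each $P_i$ is nondecreasing. The label of column $i\ge2$ is $g_i=\kappa+\sigma(\h_i-\h_{i-1})$.

The $\mathsf B_i$ converge to $B_i(x)-Kx$, and we may assume that this happens in probability, locally uniformly. We show by induction that $P_i(x)\to L_i(x)-B_i(x)$ in probability for each $x>0$. This implies the proposition. Assume the claim for $i-1$. By monotonicity of $P_{i-1}$ and continuity of its limit, we also have $\h_{i-1}(x')\le L_{i-1}(x')-Kx'+o(1)$, uniformly on $[0,x]$.

\step1 We first prove the upper bound. Let $\pi_j$ be the creation probability in row $j$. A push of column $i$ in this row requires a creation in an earlier column and none in column $i$. So the expected number of pushes made while $g_i\ge\kappa+\eta\sigma$ is at most
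\[
t^{\kappa+\eta\sigma}\sum_ji\,\pi_j(1-\pi_j)=O(\epsilon\sigma^2e^{-\eta\epsilon\sigma})=o(\sigma).
\]
Every other push occurs when $P_i\le\h_{i-1}-\mathsf B_i+\eta+o(1)$. Hence $P_i(x)\le\max_{[0,x]}(L_{i-1}-B_i)+\eta+o(1)$.

\step2 For the lower bound, fix $0<w<x'\le x$. On $[x'-w,x']$, the input of column $i$ consists of the creation variables of column $i-1$ and $\sigma(P_{i-1}(x')-P_{i-1}(x'-w))$ further units. By Lemmas \ref{attr}(ii) and \ref{relax},
\[
g_i(x')\ge\kappa-\sigma\big(P_{i-1}(x')-P_{i-1}(x'-w)\big)-o(\sigma).
\]
Letting $w\to0$ gives $P_i(x)\ge P_i(x')\ge L_{i-1}(x')-B_i(x')-o(1)$. Now let $x'$ range over a fine finite mesh. \qed

\subsection{Proof of Proposition \ref{P2}}
Let $(X,Y)$ be model $0$ or model $K^3$, with rows up to some $M_{\tau_l}$, and with heights lowered by $k/K$. Its profile is $z^3/3+\tau_lz^2$ in the first case, and $K^3\log(z+K)-K^2z+(K/2+\tau_l)z^2$ in the second. In both cases $\Psi'(0)=0$, and $|\Psi''(z)-2z|\le C$ for $|z|\le10R^3$. Fix $\eta>0$. An event is \emph{likely} if its probability tends to $1$ when the limit along the sequence is followed by $R\to\infty$.

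\step1 For $R\le\alpha\le3R^3$, we show that $\h(X+\alpha,Y)\le\h(X,Y)+\eta$ is likely. The top label of the column $\alpha$ is $\kappa+\sigma(\h(X+\alpha,Y)-\h(X,Y))$. By Lemma \ref{attr}(i), it increases stochastically if we insert a row spike of rate $\gamma=-0.9\alpha$ at the bottom. Move this row to the top by Proposition \ref{perm}. By \eqref{lpp}, the label becomes
\[
\kappa+\sigma\Big(\big(\h(X+\alpha,Y)-\h(X,Y+\gamma)\big)_++\Exp(\alpha/10)+o(1)\Big).
\]
Corollary \ref{mgf} on $[-\alpha,\alpha]$ gives $\PP(\h(X+\alpha,Y)>\alpha^2/2)\le e^{-\alpha^3/3+C\alpha^2}$. The transpose of Lemma \ref{super}(ii), with $b=0.9\alpha$ and Remark \ref{cubic}, shows that $\h(X,Y+\gamma)\ge0.8\alpha^2$ is likely. The claim follows.

The claim remains true if further column spikes are added to $X$. Indeed, once moved to the far left, they can only lower the label of the column $\alpha$. The transposed argument gives the same bound for each row of $S'$.

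\step2 Let $X'=X+\alpha_1+\dots+\alpha_{i-1}$. We show that $\h(X'+\alpha_i,Y)\ge\h(X',Y)-\eta$ is likely. Inserting a column spike of rate $-R$ at the far left can only lower the label of the column $\alpha_i$. Move the new column next to $\alpha_i$, on its left.

Split off from the top of $Y$ rows of total size $\sigma^2+O(1)$. Remark \ref{cubic} with $b=R$ applies to $X'$ and the remaining rows. By Lemma \ref{super}(iii), it is likely that the new column makes at most $\eta\sigma/2$ pushes in the top rows. Lemmas \ref{attr}(ii) and \ref{relax} now give the claim.

\step3 By Steps 1 and 2, it is likely that $\h(X+S,Y)$ is within any given distance of $\h(X,Y)$. Now place $S'$ on top of $Y$ and use \eqref{lpp} in the block where $S$ and $S'$ cross. The height $\h(X+S,Y+S')$ is at least $\h(X+S,Y)-o(1)$. Up to $o(1)$, it is at most the largest height on the left and bottom sides of the block, plus a fixed number of exponentials with rates at least $R$. So it too is likely to be close to $\h(X,Y)$.

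Finally, place $S$ to the right of $X$, and move $S'$ upward past the rows $M_{\tau_1},\dots,M_{\tau_d}$, one at a time. By Proposition \ref{perm}, before passing $M_{\tau_l}$ we may put $S'$ directly on top of that row. The move then changes only the $l$-th coordinate, from $\h(X+S,Y+S')$ to $\h(X+S,Y)$. After $d$ moves, delete $S$. Each of these changes is likely to be small. \qed

\section{Asymptotic analysis: Part II}\label{S6}
This section proves Proposition \ref{P3}, using a lemma about exponential last passage percolation.

\subsection{The smoothing lemma}
Let $(a_1,a_2,a_3)=(3,2,1)$ and $1\ge a_4\ge\dots\ge a_n>0$. An \emph{exponential row} of rate $\gamma$ maps a vector $Z_1\le\dots\le Z_n$ to
\[
z_i=\max(z_{i-1},Z_i)+\Exp(a_i+\gamma),\qquad z_0=-\infty,
\]
with independent exponentials. For $l\le3$, define $\HH_l(Z;\gamma)=\E\,e^{(a_l+\gamma)\max(z_{l-1},Z_l)}$.

\begin{lemma}\label{smooth}
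Let $Z$ and $Z'$ be random ordered vectors in $[-\varepsilon,\varepsilon]^n$, with $\varepsilon\le1$. After $n+10$ exponential rows of rate $1$, their laws are within total variation distance
\[
C\Big(\varepsilon^4+\max_{l\le3}\ \max_{\gamma\in\{1,\dots,6\}}\big|\E\HH_l(Z;\gamma)-\E\HH_l(Z';\gamma)\big|\Big),
\]
where $C$ depends only on $n$.
\end{lemma}

We prove this in Section \ref{S7}.

\subsection{Proof of Proposition \ref{P3}}
Constants below do not depend on $R$ or $k$. A quantity is \emph{negligible} if it is $O(R^{-A})$ for every $A$.

\step1 We rearrange the two models. Let $Y^*$ consist of the first rows above $w'_{K^3}$, of total size $(2R^2+1)\sigma^2/K^2+O(1)$. For large $R$ they lie below $M_{\tau_1}$. Define the \emph{corner} $(X_0,Y_0)$ to be $(X_k,Y_k\cup Y^*)$ in model $k-1$. In model $k$, let it be one column spike of rate $K$ with the rows $Y^*$, and lower all heights by $1/K$.

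By Proposition \ref{perm}, we may order the columns as $X_0$, $S$, the rest, and the rows as $Y_0$, $S'$, the rest. The two models then differ only in their corners. By \eqref{prof}, both corners have a profile of the form
\begin{equation}\label{corner}
\Psi_0(z)=R^2\zeta^2+\zeta^3/3+O(\zeta^4),\qquad \zeta=z/K,\quad|\zeta|\le1/2 .
\end{equation}
For model $k$, this is the expansion of $\log(1+\zeta)-\zeta+(R^2+\frac12)\zeta^2$. Steps 2--4 apply to either model.

\step2 Put $Z_i=\max_{l\le i}\h(X_0+\alpha_1+\dots+\alpha_l,Y_0)$. We show that the event $G=\{Z\in[-R^2/K,R^2/K]^n\}$ fails with negligible probability.

Lemma \ref{super} applies to the corner with $b=-\alpha_1$, $w=R/K$ and $L=R/3$, and $|\Psi_0'(b)|\le w$. Part (ii) gives the bound on $|Z_1|$. For the other coordinates, apply Corollary \ref{mgf} to $(X_0+\alpha_1+\dots+\alpha_{l-1},Y_0)$ and the interval $[-\alpha_l,\gamma]$. The limit there is
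\begin{equation}\label{value}
e^{\Psi_0(\gamma)-\Psi_0(-\alpha_l)}\prod_{i<l}\frac{\alpha_i+\gamma}{\alpha_i-\alpha_l}.
\end{equation}
Taking $\gamma=K/R$ gives $\E e^{(K/R)\max(Z_n,0)}\le CK^n$. Hence $\PP(Z_n>R^2/K)\le CK^ne^{-R}$.

\step3 We compute the expectations in Lemma \ref{smooth}, with $a_i=\alpha_i/R^3$. Let $l\le3$ and $\gamma\in\{R^3,2R^3,\dots,6R^3\}$. Place a test row of rate $\gamma$ on top of $Y_0$, and put $z_0=\h(X_0,Y_0+\gamma)$. By \eqref{lpp}, the expectation that converges to \eqref{value} equals
\[
(1+o(1))\,\E\,\HH_l\big(R^3(Z\vee z_0);\gamma/R^3\big),
\]
where $Z\vee z_0$ is the coordinatewise maximum.

By Lemma \ref{super}(i) and (ii), $\PP(z_0>Z_1)$ is negligible and $\E e^{18R^3z_0}\le C$. We also have $\HH_l(Z;\gamma/R^3)\le Ce^{9\max(Z_l,0)}$. Step 2 and the Cauchy--Schwarz inequality therefore show that $\E[\HH_l(R^3Z;\gamma/R^3)\mid G]$ equals \eqref{value} up to a negligible error.

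By \eqref{corner}, the values of \eqref{value} for the two models differ by $O(R^{12}K^{-4})$. Let $\mathsf z^*$ be the vector obtained from $Z$ by running the rows $S'$ as exact exponential rows, with column rates $\alpha_i$. Apply Lemma \ref{smooth} to $R^3Z$ conditioned on $G$, with $\varepsilon=R^5/K$. The last row of $S'$ cannot increase the distance. So \emph{the two laws of $\mathsf z^*$ are within total variation distance $CR^{20}K^{-4}$.}

\step4 We show that the corner is screened from the rest of the model. Let $\mathsf z\in\R^n$ be the scaled heights along $S$ just above $S'$, and fix $\eta>0$. By Lemma \ref{super}(iii), the column $\alpha_1$ makes at most $\eta\sigma$ pushes above $Y_0$, outside an event of negligible probability, uniformly in $\eta$. In that case \eqref{lpp} shows that $\mathsf z$ is within $\eta+o(1)$ of $\mathsf z^*$.

Next, let $P'$ be the number of pushes that the last row of $S'$ makes to the right of $S$. Apply the transpose of Lemma \ref{catch} to the columns $X_0+S$ and the rows below this one, with $\theta=R^3/2$ and $y=R^{-2}$. The profile $\Psi$ of this rectangle satisfies $e^{\Psi(R+\theta)-\Psi(R)}\le CR^{2n}$. Hence
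\[
\PP(P'>\eta\sigma)\le\PP(\mathsf z_n<R^{-2})+CR^{2n}e^{-R/2}.
\]
By \eqref{lpp}, $\mathsf z_n\ge Z_1+\sum_{i\ge4}\Exp(\alpha_i+R)-o(1)$. These $n-3$ exponentials have rates at most $nR$, so their sum is below $3R^{-2}$ with probability at most $CR^{-(n-3)}$. Thus $\PP(P'>\eta\sigma)\le CR^{-67}$.

\step5 Consider the region to the right of the column $\alpha_1$ and above $S'$. Its left inputs are the creation variables of that column, plus pushes. Its bottom inputs on $S$ are determined by $\mathsf z$. Its other bottom inputs are the creation variables of the last row of $S'$, plus pushes. All these creation variables are independent of $\mathsf z$.

Delete the pushes from the inputs, and let $\Xi(\mathsf z)$ be the resulting conditional expectation of $F$ given $\mathsf z$. The function $\Xi$ is the same for both models. It is bounded by $\|F\|_\infty$, and by Lemma \ref{attr}(ii) it is Lipschitz with a constant depending only on $F$ and $n$. Extend it to $\R^n$ with these properties. By Step 4 and Lemma \ref{attr}(ii), in each model
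\[
|\E F(\mathbf h^+)-\E\,\Xi(\mathsf z^*)|\le C\eta+CR^{-67}.
\]
Let $\eta\to0$ and use Step 3. Since $R^{-67}\le R^{20}K^{-4}$, the proposition follows. \qed

\section{Proof of Lemma \ref{smooth}}\label{S7}
We expand the transition density to third order, and then identify the coefficients with the functions $\HH_l$.

\step1 Put $m=n+10$, $e_i(\xi)=\prod_{l>i}(\xi+a_l)$ and $f_i(\xi)=e^{(\xi+a_i)Z_i}e_i(\xi)$. We use the transition formula of Dieker and Warren \cite{DW}, in the exponential limit of \cite[Theorem 1]{JR}. On ordered vectors $z$, the density after $m$ rows of rate $1$ is
\[
q(Z,z)=\prod_{i}(a_i+1)^m\det\big[\Lambda_jf_i\big]_{i,j=1}^n,\qquad
\Lambda_jf=\frac1{2\pi\mathrm i}\int_{-4-\mathrm i\infty}^{-4+\mathrm i\infty}\frac{e^{-(\xi+a_j)z_j}f(\xi)}{(1-\xi)^me_j(\xi)}\,d\xi .
\]

Let $f$ be a $Z_i$-derivative of $f_i$ of order at most $4$, with $|Z_i|\le1$, or a monomial of degree at most $n+2$. If $z_j<-1$, moving the contour to the left shows that $\Lambda_jf=0$. Otherwise, move the contour to $\operatorname{Re}\xi=1/2$. The new integral is $O(e^{-z_j/2})$. The residues form a divided difference at the points $-a_l\in[-a_j,0)$, $l>j$, and so they contribute $O((2+z_j)^n)$. For $j=n$ there are no residues.

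Consequently, the $Z$-derivatives of $q$ up to order $4$ vanish unless $z_1\ge-1$, and are bounded by $C(2+z_n)^{n^2}e^{-z_n/2}$. This bound is integrable over ordered $z$ with $z_1\ge-1$.

Write $T_3$ for the Taylor polynomial of degree three in $Z$ at $0$. We have shown that $q(Z,\cdot)=T_3q+O(\varepsilon^4)$ in $L^1$. We have also shown that $T_3q$ is the image of $T_3[f_1\wedge\dots\wedge f_n]$ under a bounded linear map, defined on wedge products of polynomials in $\xi$ of degree at most $n+2$. It remains to compare the expectations of $T_3[f_1\wedge\dots\wedge f_n]$ for $Z$ and $Z'$.

\step2 We reduce to three coordinates. The coefficient of $\prod_lZ_l^{k_l}$ is a multiple of $\bigwedge_l(\xi+a_l)^{k_l}e_l$. Let $i$ be the largest index with $k_i\ge1$. The first $i$ factors are divisible by $e_{i-1}$, and the degrees of the quotients add up to $\binom{i-1}2-1+\sum k_l$. The degrees of $i$ linearly independent polynomials add up to at least $\binom i2$. So the coefficient vanishes unless $\sum k_l\ge i$.

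Hence only $Z_1,Z_2,Z_3$ appear in $T_3$. After dividing $f_1,f_2,f_3$ by $e_3$, it suffices to compare the expectations of $T_3[\hat f_1\wedge\hat f_2\wedge\hat f_3]$, where
\[
\hat f_1=(\xi+1)(\xi+2)e^{(\xi+3)Z_1},\qquad \hat f_2=(\xi+1)e^{(\xi+2)Z_2},\qquad \hat f_3=e^{(\xi+1)Z_3}.
\]

\step3 Define
\[
\omega_1=\hat f_1,\qquad\omega_2=\hat f_2+e^{-Z_2}\hat f_1,\qquad
\omega_3=\hat f_3+e^{-Z_3}\hat f_2+\big(e^{-Z_2-Z_3}-\tfrac12e^{-2Z_3}\big)\hat f_1 .
\]
Then $\omega_1\wedge\omega_2\wedge\omega_3=\hat f_1\wedge\hat f_2\wedge\hat f_3$. For ordered $Z$, integrating against the exponential variables gives
\begin{equation}\label{omega}
\omega_1(\gamma)=(\gamma+1)(\gamma+2)\HH_1(Z;\gamma),\qquad\omega_2(\gamma)=(\gamma+1)\HH_2(Z;\gamma),\qquad\omega_3(\gamma)=\HH_3(Z;\gamma).
\end{equation}

The values of $\omega_1$, $\omega_2$ and $\omega_3$ at $\xi=(-1,-2,-3)$ are $(0,0,2)$, $(0,-1,0)$ and $(1,0,0)$. These do not depend on $Z$. So $\omega_l=\omega_l^0+\tilde\omega_l$, where $\omega_l^0$ is the value at $Z=0$, and all Taylor coefficients of $\tilde\omega_l$ are multiples of $\varrho=(\xi+1)(\xi+2)(\xi+3)$.

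Decompose $\R[\xi]$ as the direct sum of the polynomials of degree at most $2$ and the multiples of $\varrho$. In the expansion of $\bigwedge_l(\omega_l^0+\tilde\omega_l)$, the terms with two or three factors $\tilde\omega_l$ form exactly the component with at least two factors in the second summand.

We claim that this component has no Taylor coefficient of order at most three. Each such coefficient of $\bigwedge\hat f_l$ is a combination of wedges $\xi^{d_1}\wedge\xi^{d_2}\wedge\xi^{d_3}$ with distinct $d_i$ and $d_1+d_2+d_3\le6$. At most one $d_i$ can be $3$ or more, since $0+3+4>6$. This proves the claim.

Therefore $T_3[\hat f_1\wedge\hat f_2\wedge\hat f_3]$ is a fixed \emph{affine} function of $T_3\omega_1$, $T_3\omega_2$ and $T_3\omega_3$. Each $T_3\omega_l$ has degree at most five in $\xi$, so it is determined linearly by its values at $\xi=1,\dots,6$. These values equal $\omega_l(\xi)+O(\varepsilon^4)$. Taking expectations and using \eqref{omega} completes the proof. \qed

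\section{Comparison to previous works}\label{S8}
The argument of \cite{Dim} analyzes a series for a joint $t$-Laplace transform, and a cross term in that series forces the parameters to be small. We share with it only the link to Hall--Littlewood processes, which enters through Proposition \ref{perm}. The proof in \cite{ACH1} goes through tightness of Gibbsian line ensembles at fixed $t$. Quastel and Sarkar \cite{QS} compare exclusion processes with TASEP through Dirichlet forms, and also treat the long time limit of the KPZ equation.

The closest method is that of Vir\'ag \cite{Vir}, from whom we take the idea of probing a model with near-critical lines that commute with it. He characterizes the KPZ fixed point by Baik--Ben Arous--P\'ech\'e statistics of all ranks, whose convergence is an input from exact formulas. He applies this to polymers and suggests that the six-vertex model might be treated in a similar way. In our approach the replacement scheme makes a third order expansion sufficient, and at that order only the identity of Proposition \ref{ejs} is needed. This identity is a version of one due to Rains \cite{Rai} and Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}. Landon and Sosoe \cite{LS} used it for the six-vertex model. Lemmas \ref{attr} and \ref{burke} are the usual second class particle coupling and Burke property.

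Theorem \ref{main} gives no rate of convergence, and it concerns the one-time process from step initial data. We do not extend the Airy sheet and directed landscape limits of \cite{ACH1} to the present range of parameters.

\end{document}
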